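\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\scal}[2]{\langle #1 , #2 \rangle}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textsf{Step~#1:}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Minimal entropy among Finsler metrics]{Minimal entropy of rank one spaces \\ among Finsler metrics}
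\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Besson, Courtois and Gallot conjectured that their minimal entropy theorem extends to Finsler metrics. We prove this, for the Hausdorff volume and \emph{with the equality case}, near \emph{every} closed negatively curved locally symmetric space of dimension $n \geq 3$, and hence in a neighborhood of the whole space of Riemannian metrics. For \emph{arbitrary} Finsler metrics, we prove the conjectured lower bound on the entropy up to a factor of order $\sqrt{\log n}$, where the previous bound lost a factor of order $\sqrt{n}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether negatively curved locally symmetric metrics still have the least entropy when Finsler metrics are allowed to compete. By a Finsler metric on a manifold $N$ we mean a continuous function $F : TN \to \RR$ that restricts to a norm on each tangent space; in particular $F(-v) = F(v)$. We call $F$ \emph{smooth} if it is $C^{\infty}$ off the zero section.

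Let $N$ be closed, connected and of dimension $n$, and let $D_F$ be the distance defined by $F$ on the universal cover. The \emph{entropy} $h(F)$ is the exponential growth rate of the volume of $D_F$-balls. Equivalently, it is the critical exponent of the series $\sum_{\gamma \in \pi_1 N} e^{-s D_F(o , \gamma o)}$. To normalize it we need a volume. In a chart, let $L_x \subseteq T_x^*N$ be the dual unit ball of $F$, so that its polar $L_x^{\circ}$ is the unit ball, and let $\omega_n$ be the volume of the Euclidean unit ball. The Busemann volume, which is the Hausdorff measure of $F$, and the Holmes--Thompson volume are
$$
\Vol_F(N) = \int_N \frac{\omega_n}{|L_x^{\circ}|} \, dx
\qquad \text{and} \qquad
\Vol^{\HT}_F(N) = \int_N \frac{|L_x|}{\omega_n} \, dx .
$$
They give two scale invariant quantities
$$
\cE(F) := h(F)^n \Vol_F(N) \qquad \text{and} \qquad \cE^{\HT}(F) := h(F)^n \Vol^{\HT}_F(N) .
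$$
These agree when $F$ is Riemannian, and $\cE \geq \cE^{\HT}$ by the Blaschke--Santal\'o inequality.

\medskip

Throughout the paper, $(M , g_0)$ is a closed connected locally symmetric space of negative curvature and dimension $n \geq 3$. We write $F_0$ for its norm and $SM$ for its unit tangent bundle. Following Katok's work on surfaces \cite{Kat82}, the Riemannian problem was solved by the next theorem.

\begin{theorem}[Besson--Courtois--Gallot, \cite{BCG95} and \cite{BCG96}] \label{thm:BCG}
Let $F$ be a Riemannian metric on a closed manifold $N$ homotopy equivalent to $M$. Then
\begin{enumerate}
\item $\cE(F) \geq \cE(F_0)$, and
\item equality holds if and only if $(N , F)$ is homothetic to $(M , F_0)$.
\end{enumerate}
\end{theorem}

As recalled in \cite{CNV}, the same authors conjectured that this remains true for Finsler metrics. Verovic \cite{Ver99} proved that $F_0$ is a critical point of $\cE$ among Finsler metrics, and that the analogous inequality fails in higher rank. Boland and Newberger \cite{BN01} obtained an inequality in negative flag curvature for a modified functional, which contains a factor measuring the eccentricity of $F$.

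The choice of volume matters. Colbois, Newberger and Verovic \cite{CNV} deformed hyperbolic surfaces through non-Riemannian metrics with constant $\cE^{\HT}$, and symplectic deformations of the cotangent bundle do the same in every dimension (see \cite{AASS}). So, of the two volumes, only the Hausdorff measure can satisfy both points of Theorem~\ref{thm:BCG}. The symmetry of the norms is also necessary, since adding a small exact $1$-form to $F_0$ preserves the entropy and decreases the Busemann volume.

As far as we know, it has remained open whether $F_0$ is even a local minimum of $\cE$. The best general bound we know of comes from comparing the dual unit balls with their Loewner ellipsoids.

\begin{theorem}[Abbondandolo--Alves--Sa\u{g}lam--Schlenk, \cite{AASS}] \label{thm:AASS}
Every Finsler metric $F$ on $M$ satisfies $\cE^{\HT}(F) \geq \alpha_n^n \, \cE(F_0)$, where $\alpha_n = 2 (n! \, \omega_n)^{-1/n} \sim \sqrt{2e / (\pi n)}$.
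\end{theorem}

Our main result is the following. Smooth Finsler metrics on $M$ are compared through their restrictions to $SM$.

\begin{maintheorem}
Let $(M , g_0)$ be a closed negatively curved locally symmetric space of dimension $n \geq 3$.
\begin{enumerate}
\item For some $r = r(n)$, there is a $C^r$-neighborhood $\cU$ of $F_0$ among smooth Finsler metrics in which $\cE(F) \geq \cE(F_0)$, with equality if and only if $F$ is homothetic to $F_0$. More precisely, there is $C > 0$ such that each $F \in \cU$ satisfies
$$
\| \lambda \, \psi^* F - F_0 \|_{C^3}^{5/2} \leq C \big( \cE(F) - \cE(F_0) \big)
$$
for some $\lambda > 0$ and some diffeomorphism $\psi$ of $M$.

\smallskip

\item Suppose $M$ is oriented. Let $F$ be \emph{any} Finsler metric on a closed connected oriented $n$-manifold $N$, and let $\varphi : N \to M$ be continuous. Then
$$
\cE(F) \geq \cE^{\HT}(F) \geq \Big( \frac{\alpha}{\sqrt{\log n}} \Big)^{n} \, |\deg \varphi| \; \cE(F_0) ,
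$$
where $\alpha > 0$ is an \emph{absolute} constant.
\end{enumerate}
\end{maintheorem}

This falls short of the full conjecture. We do not know whether the sharp inequality for $\cE$ holds far from Riemannian metrics, nor whether $\sqrt{\log n}$ can be replaced by a constant.

\medskip

The difficulty in point~(1) is that a non-Riemannian perturbation which keeps the mean length of unit vectors \emph{decreases} the volume at second order. Two effects increase the entropy in return: geodesics bend in order to become shorter, and the measure of maximal entropy moves towards the shorter ones. We show that they always win, by combining a Casimir identity, a Bochner inequality and an inequality for the discrete series of $\mathrm{PSL}_2(\RR)$. For Riemannian perturbations, the second variation of entropy was studied by Pollicott \cite{Pol94}, and through representation theory by Flaminio \cite{Fla95}. The passage from a second variation to a whole neighborhood follows Guillarmou and Lefeuvre \cite{GL19}; see also \cite{GKL22} and \cite{Hum}.

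In point~(2), the barycenter method of \cite{BCG95} can lose a factor $\sqrt{n}$, because a measure at infinity may concentrate on the few directions in which the norm is large. We keep the measures of \cite{BCG95}, but average over their exponential tilts. This lets us test the norm against the uniform measure on a sphere, as Katok did for surfaces and as Burago and Ivanov did near flat metrics \cite{BI10}. No barycenter map is constructed: a volume estimate takes the place of the usual Hessian estimate.

\medskip

The Main Theorem has the following consequences.

\begin{corollary} \label{cor:open}
Let $N$ be a closed manifold homotopy equivalent to $M$. Then both points of Theorem~\ref{thm:BCG} hold on a $C^r$-open set of smooth Finsler metrics on $N$ that contains \emph{all} smooth Riemannian metrics.
\end{corollary}

\begin{corollary} \label{cor:spectrum}
Let $F \in \cU$, and suppose that the marked length spectrum of $F$ is greater than or equal to that of $F_0$. Then $\Vol_F(M) \geq \Vol_{F_0}(M)$, with equality only if $F$ is isometric to $F_0$.
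\end{corollary}

The last corollary determines, up to a factor of order $\sqrt{\log n}$, the minimal topological entropies of Finsler flows on $M$ whose values are asked for in \cite{AASS}.

\begin{corollary} \label{cor:top}
Let $F$ be a smooth strongly convex Finsler metric on $M$, whose norms are now allowed to be \emph{asymmetric}. Then the topological entropy of its geodesic flow satisfies
$$
h_{\mathrm{top}}(F) \Vol^{\HT}_F(M)^{1/n} \geq \frac{\alpha}{4 \sqrt{\log n}} \; h(F_0) \Vol_{F_0}(M)^{1/n} .
$$
\end{corollary}

\section{Proofs of the Corollaries}

We first deduce the three corollaries from the Main Theorem.

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $F_1$ be a Riemannian metric on $N$. If it is homothetic to $F_0$, point~(1) of the Main Theorem provides a neighborhood of $F_1$ in which both statements hold. Otherwise $\cE(F_1) > \cE(F_0)$ by Theorem~\ref{thm:BCG}. This strict inequality persists near $F_1$, since $e^{-t} F_1 \leq F \leq e^{t} F_1$ implies $\cE(F) \geq e^{-2nt} \cE(F_1)$.
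\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
As $\pi_1 M$ is a hyperbolic group, $h(F)$ is the exponential growth rate of the number of free homotopy classes of $F$-length at most $T$ (see \cite{CK02}). Hence $h(F) \leq h(F_0)$, and $\cE(F) \geq \cE(F_0)$ gives the inequality between volumes. If the volumes agree, then $\cE(F) = \cE(F_0)$. So $F$ is homothetic to $F_0$, and the ratio must be $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
Passing to a double cover, we may assume that $M$ is oriented. Let $F'(v) := F(v) + F(-v)$. Since $F' \geq F$, Manning's inequality \cite[Appendix~A]{AASS} gives $h_{\mathrm{top}}(F) \geq h(F) \geq h(F')$. The dual ball of $F'$ is $L_x - L_x$, whose volume is at most $4^n |L_x|$ by the Rogers--Shephard inequality. Now apply point~(2) of the Main Theorem to $F'$ and the identity map.
\end{proof}

\section{Proof of the Main Theorem}

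Point~(1) occupies Sections~\ref{sec:setting} to~\ref{sec:local}. Point~(2) is independent of it and is proved in Section~\ref{sec:global}.

\subsection{The setting} \label{sec:setting}

The universal cover $\tilde{M}$ is a hyperbolic space over a division algebra of real dimension $d \in \{1 , 2 , 4 , 8\}$, with $n \geq 2d$. We scale $g_0$ so that its largest sectional curvature is $-1$; the curvature then lies in $[-4 , -1]$.

Write $\tilde{M} = G / K$, where $G$ is the identity component of the isometry group, with Cartan decomposition $\mathfrak{g} = \mathfrak{k} \oplus \mathfrak{p}$. Propositions~\ref{prop:expansion} and~\ref{prop:positive} below may be proved on a finite cover of $M$. So, until Section~\ref{sec:local}, we assume that $M = \Gamma \backslash G / K$ with $\Gamma \subseteq G$.

Choose an orthonormal basis $X , H_2 , \ldots , H_n$ of $\mathfrak{p}$ such that $\mathrm{ad}_X^2 H_i = \kappa_i^2 H_i$ with $\kappa_i \in \{1 , 2\}$. The value $1$ occurs $m_1 = n - d$ times and the value $2$ occurs $m_2 = d - 1$ times. We have $m_1 > m_2$ and
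$$
h_0 := h(F_0) = m_1 + 2 m_2 = n + d - 2 .
$$
The plane spanned by $X$ and $H_i$ is tangent to a totally geodesic surface of curvature $-\kappa_i^2$. Thus there is $V_i \in \mathfrak{k}$ with
\begin{equation} \label{equ:brackets}
[X , H_i] = -\kappa_i^2 V_i , \qquad [V_i , X] = H_i , \qquad [V_i , H_i] = -X .
\end{equation}

We let $G$ act by right translations on $L^2(\Gamma \backslash G)$, taken for the invariant probability measure, with norm $\| \cdot \|$. Functions on $SM$ are identified with functions on $\Gamma \backslash G$ that are invariant under the stabilizer $K_X$ of $X$ in $K$. On such functions, $X$ generates the geodesic flow, $H_i$ is a horizontal derivative, and $V_i$ is the derivative along the great circle $X \cos t + H_i \sin t$. We write $\Pi_i$ for the orthogonal projection onto $\ker V_i$.

Let $\cS$ be the space of smooth real functions $f$ on $SM$ that are even and have mean zero. We expand $f = f_0 + f_2 + f_4 + \cdots$, where $f_j$ is a spherical harmonic of degree $j$ on each fiber. Put
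$$
\sigma(u , u') := \int_{\RR} \scal{e^{tX} u}{u'} \, dt .
$$
If $u$ is smooth on $\Gamma \backslash G$ and $u' \in \cS$, the integrand decays exponentially: average $u$ over $K_X$ and use the exponential mixing of the geodesic flow \cite{Moo87}. In particular $\sigma(Xu , u') = 0$. For $f \in \cS$, the number $\Var(f) := \sigma(f , f) \geq 0$ is the usual dynamical variance. Finally, define
$$
E_i := H_i - X V_i , \qquad B_i(f) := \| (\kappa_i + X)^{-1} E_i f \|^2 , \qquad B(f) := \sum_i B_i(f) ,
$$
and
\begin{equation} \label{equ:Q}
Q(f) := B(f) + h_0 \Var(f) - (n + 1) \|f\|^2 + 2n \|f_0\|^2 .
\end{equation}

\subsection{A lower bound to second order}

In this subsection and in Section~\ref{sec:local}, constants depend only on $(M , g_0)$.

\begin{proposition} \label{prop:expansion}
Let $F$ be a Finsler metric equal to $1 + f$ on $SM$, where $f \in \cS$. If $\delta := \|f\|_{C^3}$ is small enough, then
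$$
\frac{\cE(F)}{\cE(F_0)} \geq 1 + \frac{n}{2} \, Q(f) - C \delta^3 .
$$
\end{proposition}

We need two standard facts about the pressure $P$ of the geodesic flow of $g_0$ (see \cite{PP90}, \cite{KKPW} and \cite{Pol94}). First, for a H\"older function $u$, the number $P(u)$ is the exponential growth rate of $\sum \exp \int_{\gamma} u$, summed over closed geodesics $\gamma$ with length in $[T , T + 1)$. Second, $P$ is analytic on $C^{1/4}(SM)$. As the Liouville measure has maximal entropy, its expansion at $0$ is
\begin{equation} \label{equ:pressure}
P(u) = h_0 + \int u + \frac{1}{2} \Var(u) + O(\|u\|_{C^{1/4}}^3) .
\end{equation}
Here $\Var$ is extended to a continuous quadratic form on $C^{1/4}(SM)$ that is unchanged by adding constants.

\begin{proof}
We shorten the closed geodesics of $g_0$, and then count them.

\step{1}
Set
$$
W_i := -(\kappa_i^2 - X^2)^{-1} E_i f = -\frac{1}{2 \kappa_i} \int_{\RR} e^{-\kappa_i |t|} \, e^{tX} E_i f \, dt .
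$$
These are the components of a vector $W(v) \perp v$ that depends only on $v \in SM$. The flow $e^{tX}$ is $C e^{2|t|}$-Lipschitz, so $\|e^{tX} u\|_{C^{1/4}} \leq C e^{|t|/2} \|u\|_{C^1}$. Hence $W_i$ and $X W_i$ are $O(\delta)$ in $C^{1/4}$. The function
$$
b := \sum_i \big( (X W_i)^2 + \kappa_i^2 W_i^2 \big)
$$
on $SM$ is therefore $O(\delta^2)$ in $C^{1/4}$, and $\int b = B(f)$.

Let $\gamma$ be a closed unit speed geodesic of $g_0$, and consider the closed curve $\hat{\gamma}(t) := \exp_{\gamma(t)} W(\gamma'(t))$. Its $g_0$-speed is $1 + b/2 + O(\delta^3)$. Its $F$-speed is thus
$$
1 + f + \frac{b}{2} + \sum_i \big( W_i \cdot H_i f + X W_i \cdot V_i f \big) + O(\delta^3) ,
$$
evaluated at $\gamma'(t)$. Integrating by parts along $\gamma$, the sum contributes $\int_{\gamma} \sum_i W_i \cdot E_i f = -\int_{\gamma} b$. So the $F$-length of $\hat{\gamma}$ is at most $\int_{\gamma} a$, where
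$$
a := 1 + f - b/2 + C \delta^3 .
$$

\step{2}
The conjugacy class of $\gamma$ therefore contains an element $g$ with $D_F(o , go) \leq \int_{\gamma} a + C$. Distinct closed geodesics give distinct classes, so $\sum_{\gamma} \exp(-s \int_{\gamma} a)$ converges for $s > h := h(F)$. Letting $s$ decrease to $h$, we get $P(-ha) \leq 0$.

Now $P(-ha) = -h + P(-h(a - 1))$ and $h = h_0 + O(\delta)$. Equation~\eqref{equ:pressure} then gives
$$
\frac{h}{h_0} \geq 1 + \frac{1}{2} B(f) + \frac{h_0}{2} \Var(f) - C \delta^3 .
$$

\step{3}
The density of $\Vol_F$ with respect to $\Vol_{F_0}$ is the inverse of the mean of $(1 + f)^{-n}$ over the fiber. Since $\int f = 0$,
$$
\frac{\Vol_F(M)}{\Vol_{F_0}(M)} = 1 - \frac{n(n + 1)}{2} \|f\|^2 + n^2 \|f_0\|^2 + O(\delta^3) .
$$
Combining this with Step~2 proves the proposition.
\end{proof}

\subsection{Bending inside a totally geodesic plane}

We now study one term $B_i$ at a time. Let $\cC_i := -X^2 - H_i^2 + \kappa_i^2 V_i^2$ be the Casimir element of the Lie algebra~\eqref{equ:brackets}. The first point below extends the Pestov identity to functions that are not coboundaries.

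\begin{lemma} \label{lem:plane}
For every $f \in \cS$ and every $i$, we have
\begin{enumerate}
\item $B_i(f) = \|V_i f\|^2 - \|f\|^2 + \dfrac{1}{2 \kappa_i} \, \sigma(\cC_i f , f)$,
\item $B_i(f) + \kappa_i \Var(f) \geq 3 \|f\|^2 - 4 \|\Pi_i f\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dividing $X$ and $H_i$ by $\kappa_i$ leaves $B_i$ unchanged, multiplies $\sigma$ by $\kappa_i$ and divides $\cC_i$ by $\kappa_i^2$. We may therefore assume $\kappa_i = 1$, and we drop the index $i$.

Since $e^{2\pi V} f = f$, the function $f$ generates a unitary representation of $\mathrm{PSL}_2(\RR)$. By Bargmann's classification \cite{Kna86}, this representation is an orthogonal sum $\mathcal{H}' \oplus \mathcal{H}''$ of the following kind. On $\mathcal{H}'$ we have $\cC \geq -2$. The space $\mathcal{H}''$ is a Hilbert sum of discrete series representations, on which $\cC = -k(k - 1)$ for integers $k \geq 3$. Discrete series are tempered, so by \cite{CHH88} smooth vectors of $\mathcal{H}''$ satisfy
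\begin{equation} \label{equ:tempered}
|\scal{e^{tX} u}{u'}| \leq C e^{-|t|/4} \, \|(1 - V^2) u\| \, \|(1 - V^2) u'\| .
\end{equation}

\step{1}
Let $u$ be either $f$ or a smooth vector of $\mathcal{H}''$. Put $U_{\pm} := H \pm V$. From~\eqref{equ:brackets} we get $[X , U_+] = -U_+$ and $-U_- U_+ = \cC + X^2 - X$. Let
$$
Z := (1 + X)^{-1} U_+ u = \int_0^{\infty} e^{-t} e^{-tX} U_+ u \, dt = \int_0^{\infty} U_+ e^{-tX} u \, dt .
$$
Then $(1 + X)^{-1} E u = Z - Vu$. As $X$ is skew-adjoint, $\|Z\|^2 = \operatorname{Re} \scal{Z}{U_+ u}$. Hence
\begin{align*}
\|Z - Vu\|^2 & = \|Vu\|^2 + \operatorname{Re} \scal{Z}{U_- u} \\
& = \|Vu\|^2 + \operatorname{Re} \int_0^{\infty} \scal{(\cC + X^2 - X) e^{-tX} u}{u} \, dt .
\end{align*}
The terms $X^2$ and $-X$ contribute $\operatorname{Re} \scal{Xu}{u} = 0$ and $-\|u\|^2$. So
\begin{equation} \label{equ:identity}
\|(1 + X)^{-1} E u\|^2 = \|Vu\|^2 - \|u\|^2 + \tfrac{1}{2} \sigma(\cC u , u) ,
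\end{equation}
which proves point~(1).

\step{2}
We claim that every smooth vector $u \in \mathcal{H}''$ satisfies
\begin{equation} \label{equ:discrete}
\tfrac{1}{2} \sigma((\cC + 2) u , u) \geq 4 \|u\|^2 - \|Vu\|^2 .
\end{equation}
By~\eqref{equ:tempered}, it is enough to treat finite sums of weight vectors in one irreducible summand. Put $c := k(k - 1)$. Up to complex conjugation, this summand has an orthonormal basis $(e_j)_{j \geq k}$ with
$$
V e_j = \sqrt{-1} \, j \, e_j , \qquad X e_j = a_j e_{j+1} - a_{j-1} e_{j-1} , \qquad a_j = \tfrac{1}{2} \sqrt{j(j + 1) - c} ,
$$
where $a_{k-1} = 0$. The Hermitian form $\sigma$ is nonnegative, and each $X e_j$ lies in its kernel. Therefore, for $u = \sum u_j e_j$,
$$
\sigma(u , u) = \Big| \sum_{j \in I} y_j u_j \Big|^2 , \qquad I := \{ k , k + 2 , k + 4 , \ldots \} ,
$$
where the numbers $y_j \geq 0$ satisfy $a_{j+1} y_{j+2} = a_j y_j$. In particular they are nonincreasing.

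The left side of~\eqref{equ:identity} is nonnegative. Taking $u_j = y_j / (j^2 - 1)$ on larger and larger finite subsets of $I$, we obtain
\begin{equation} \label{equ:sum}
\frac{c}{2} \sum_{j \in I} \frac{y_j^2}{j^2 - 1} \leq 1 .
\end{equation}
Next, set $t_j := y_j^2 \, \dfrac{j(j - 1) - c}{j(j - 1)(j - 2)}$. Then $t_k = 0$ and $t_j \to 0$. The recursion gives $t_{j+2} = y_j^2 \, \dfrac{j(j + 1) - c}{j(j + 1)(j + 2)}$, whence
$$
t_{j+2} - t_j = 2 y_j^2 \Big( \frac{c - 2}{j^2 - 4} - \frac{c}{j^2 - 1} \Big) .
$$
Summing over $I$ and using~\eqref{equ:sum}, we find $\frac{c - 2}{2} \sum_{j \in I} y_j^2 / (j^2 - 4) \leq 1$. By the Cauchy--Schwarz inequality,
$$
\frac{c - 2}{2} \, \sigma(u , u) \leq \sum_j (j^2 - 4) |u_j|^2 ,
$$
and this is~\eqref{equ:discrete}.

\step{3}
Write $f = f' + f''$ with $f' \in \mathcal{H}'$ and $f'' \in \mathcal{H}''$. The function $t \mapsto \scal{e^{tX} (\cC + 2) f'}{f'}$ is positive definite. It is integrable, being the difference of the corresponding functions for $f$ and $f''$. So its integral is nonnegative, and~\eqref{equ:identity} and~\eqref{equ:discrete} give
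\begin{align*}
B_i(f) + \Var(f) & = \|Vf\|^2 - \|f\|^2 + \tfrac{1}{2} \sigma((\cC + 2) f , f) \\
& \geq 3 \|f\|^2 + \|V f'\|^2 - 4 \|f'\|^2 .
\end{align*}
As $f$ is even, $e^{\pi V} f' = f'$, so only even weights occur in $f'$. Hence $\|V f'\|^2 - 4 \|f'\|^2 \geq -4 \|\Pi f'\|^2 = -4 \|\Pi f\|^2$, and point~(2) follows.
\end{proof}

\subsection{Positivity of the second variation}

\begin{proposition} \label{prop:positive}
Let $f \in \cS$. Then
\begin{enumerate}
\item $Q(f) \geq \displaystyle \frac{1}{4} \sum_{j \geq 4} \frac{\|f_j\|^2}{j(j + n - 2)}$, and
\item $Q(f) \geq \frac{1}{4} \Var(f)$ if $f = f_0 + f_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We combine the two points of Lemma~\ref{lem:plane}, with weights that depend on the eigenvalue of the Casimir operator of $G$.

\step{1}
For $\kappa = 1 , 2$, put $\Delta_{\kappa} := -\sum_{\kappa_i = \kappa} V_i^2$. On $SM$, the operator $\Delta_1 + \Delta_2$ is the Laplacian of the fibers, and $\Delta_2$ is the Laplacian along their Hopf spheres, which are great spheres of dimension $d - 1$.

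Take the invariant form on $\mathfrak{g}$ that extends the metric of $\mathfrak{p}$. For its negative, the vectors $\kappa_i V_i$ are an orthonormal basis of the orthogonal complement in $\mathfrak{k}$ of the Lie algebra of $K_X$. So the Casimir operator of $G$ acts on functions on $SM$ as
\begin{equation} \label{equ:casimir}
\cC = -X^2 - \sum_i H_i^2 - (\Delta_1 + 4 \Delta_2) = \sum_i \cC_i + (n - 2) X^2 .
\end{equation}
Since $\Gamma \backslash G$ is compact, $L^2(\Gamma \backslash G)$ is the Hilbert sum of the eigenspaces of $\cC$. The projections onto them commute with $G$, so they preserve $\cS$ and the degree. The resulting expansion of $f$ converges in $C^{\infty}$, and every term of~\eqref{equ:Q} is additive along it. We may thus assume
$$
\cC f = -c f \qquad \text{for some } c \in \RR .
$$

Decompose $f$ further into its nonzero $K$-isotypic components $u$, which are complex functions on $SM$. The representation of $K$ on $L^2(K / K_X)$ has no multiplicities \cite{Kos69}. Hence each $u$ has a single even degree $j$, and satisfies $\Delta_{\kappa} u = \lambda_{\kappa} u$ with $\lambda_1 + \lambda_2 = j(j + n - 2)$. On each Hopf sphere $u$ is a polynomial of degree $j$. Therefore
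\begin{equation} \label{equ:lambda}
0 \leq \lambda_2 \leq j(j + d - 2) \qquad \text{and} \qquad \lambda_1 \geq j m_1 ,
\end{equation}
with $\lambda_2 = 0$ when $d = 1$.

\step{2}
The components of $f$ constrain $c$. If one has degree $0$, then $c \leq 0$ by~\eqref{equ:casimir}. If $u$ has degree $j \geq 2$, we claim that
\begin{equation} \label{equ:bochner}
c \leq \Big( 1 - \frac{1}{j} \Big) (\lambda_1 + 4 \lambda_2) .
\end{equation}
Indeed, $u(v) = T(v , \ldots , v)$ for a trace free symmetric tensor $T$ on $M$. On a locally symmetric space, $\cC$ acts on tensors as the Lichnerowicz Laplacian $\nabla^* \nabla + \mathcal{R}$. By~\eqref{equ:casimir}, its curvature term is $\mathcal{R} T = -(\lambda_1 + 4 \lambda_2) T$. Regard $T$ as a $1$-form with values in symmetric $(j - 1)$-tensors. The $j$ slots of $T$ contribute equally to $\scal{\mathcal{R} T}{T}$, so the Bochner formula reads
$$
\|\nabla T\|^2 + \frac{1}{j} \scal{\mathcal{R} T}{T} = \|d^{\nabla} T\|^2 + \|\operatorname{div} T\|^2 \geq 0
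$$
(for $j = 2$ this is the formula used by Koiso; see \cite[Chapter~12]{Bes87}). As $-c \|T\|^2 = \|\nabla T\|^2 + \scal{\mathcal{R} T}{T}$, the claim follows.

For $j = 2$, it gives $c \leq n$ if $d = 1$, and $c \leq n + 3d$ if $d \geq 2$. In both cases, since $n \geq 3$ and $n \geq 2d$,
\begin{equation} \label{equ:threshold}
f_0 + f_2 \neq 0 \quad \Longrightarrow \quad c \leq c_0 := 2 m_1 + 8 m_2 - 1 .
\end{equation}

\step{3}
To each component $u$ we attach the numbers
$$
\Lambda := \lambda_1 + 2 \lambda_2 - h_0
\qquad \text{and} \qquad
\rho_{\kappa} := \sum_{\kappa_i = \kappa} \Big( 3 - 4 \frac{\|\Pi_i u\|^2}{\|u\|^2} \Big) \geq -m_{\kappa} .
$$
The projections $\Pi_i$ preserve the $K$-isotypic subspaces. So Lemma~\ref{lem:plane} and~\eqref{equ:casimir} give
$$
\sum_i \kappa_i B_i(f) + \frac{c}{2} \Var(f) = \sum_u \Lambda \|u\|^2
$$
and
$$
\sum_{\kappa_i = \kappa} B_i(f) + \kappa m_{\kappa} \Var(f) \geq \sum_u \rho_{\kappa} \|u\|^2 .
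$$
Take weights $\theta , \beta_1 , \beta_2 \geq 0$ with $\theta + \beta_1 \leq 1$ and $2 \theta + \beta_2 \leq 1$. Since each $B_i(f)$ is nonnegative, we get
\begin{equation} \label{equ:master}
B(f) + h_0 \Var(f) \geq \varepsilon \Var(f) + \sum_u A(u) \|u\|^2 ,
\end{equation}
where
$$
\varepsilon := h_0 - \frac{\theta c}{2} - \beta_1 m_1 - 2 \beta_2 m_2
\qquad \text{and} \qquad
A(u) := \theta \Lambda + \beta_1 \rho_1 + \beta_2 \rho_2 .
$$
In view of~\eqref{equ:Q}, we must compare $A(u)$ with $1 - n$ when $j = 0$, and with $n + 1$ when $j \geq 2$.

\step{4}
Suppose $c \leq c_0$, and take $(\theta , \beta_1 , \beta_2) = (\frac12 , \frac12 , 0)$. Then $\varepsilon \geq 1/4$.

If $j \leq 2$, only the frequencies $0$ and $\pm 2$ occur in $u$ along great circles. Thus $3 \|u\|^2 - 4 \|\Pi_i u\|^2 = \|V_i u\|^2 - \|u\|^2$, and $\rho_1 = \lambda_1 - m_1$. As $h_0 + m_1 = 2(n - 1)$, we obtain $A(u) = j(j + n - 2) - (n - 1)$. This is exactly $1 - n$ for $j = 0$ and $n + 1$ for $j = 2$. If $j \geq 4$, then
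$$
A(u) \geq \tfrac{1}{2} \big( 4(n + 2) - h_0 - m_1 \big) = n + 5 .
$$
This proves point~(1) for $c \leq c_0$. By~\eqref{equ:threshold}, it also proves point~(2).

If $c_0 < c \leq 4 h_0$, all components have degree $j \geq 4$. The weights $(\frac12 , 0 , 0)$ give $\varepsilon \geq 0$ and again $A(u) \geq n + 5$.

\step{5}
Suppose finally that $c > 4 h_0$, so that again $j \geq 4$ for all components. We shall find weights for which $\varepsilon = 0$ and $A(u) \geq n + 1 + 1/c$. This suffices, because $c \leq 4 j(j + n - 2)$ by~\eqref{equ:bochner}.

From~\eqref{equ:lambda} and~\eqref{equ:bochner} we get
$$
2 \Lambda - c \geq \lambda_1 - 2 h_0 + \frac{\lambda_1 + 4 \lambda_2}{j} \geq 4 m_1 - 2 h_0 + n + 2 = 3(m_1 - m_2 + 1) ,
$$
and, when $\lambda_2 = 0$, also $\Lambda - c \geq j + n - 2 - h_0 \geq 4 - d$. Hence
\begin{equation} \label{equ:gaps}
\Lambda \geq \frac{c}{2} + 3 \ \text{ always}, \qquad \Lambda \geq c + 2 \ \text{ if } \lambda_2 = 0 \text{ and } d \leq 2 .
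\end{equation}
For $d = 2$ the Hopf spheres are circles, so $\rho_2 = 3$ if $\lambda_2 > 0$, and $\rho_2 = -1$ if $\lambda_2 = 0$.

\smallskip

\emph{Case $d \neq 2$.} Take the weights $(2 h_0 / c , 0 , 0)$. If $d = 1$, then $A(u) \geq 2 h_0 + 4 h_0 / c$, and $2 h_0 = 2(n - 1) \geq n + 1$. If $d \geq 4$, then $A(u) \geq h_0 \geq n + 2$.

\smallskip

\emph{Case $d = 2$ and $n \geq 6$.} Here $h_0 = n$. Take the weights $(\theta , 0 , 1 - 2 \theta)$ with $\theta := 2(n - 2) / (c - 8)$. Then $1/c \leq \theta < 1/2$ and $\theta c = 2n - 4 + 8 \theta$. If $\lambda_2 > 0$,
$$
A(u) \geq \theta (c/2 + 3) + 3 (1 - 2 \theta) = n + 1 + \theta .
$$
If $\lambda_2 = 0$,
$$
A(u) \geq \theta (c + 2) - (1 - 2 \theta) = 2n - 5 + 12 \theta \geq n + 1 + \theta .
$$

\smallskip

\emph{Case $d = 2$ and $n = 4$.} Here $K = \mathrm{U}(2)$, and we first show that $\rho_1 \geq 3$. Let $\kappa_i = 1$. In the complex basis $(X , H_i)$ of $\mathfrak{p}$, the element $V_i$ generates the real rotations in $\mathrm{SU}(2)$. Under $\mathrm{SU}(2)$, the component $u$ lies in a multiple of the representation of spin $J = j/2 \geq 2$, and it is a weight vector for the diagonal torus. The axes of $V_i$ and of this torus are perpendicular. So $\|\Pi_i u\|^2 / \|u\|^2$ is the squared norm of one weight component of the $V_i$-fixed unit vector of spin $J$. In other words, it is a Fourier coefficient of the Legendre polynomial
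$$
P_J(\cos t) = \sum_{a + b = J} p_a \, p_b \, e^{\sqrt{-1} (a - b) t} , \qquad p_a := 4^{-a} \binom{2a}{a} .
$$
For $J \geq 2$ these coefficients are at most $\max(p_2 , p_1^2) = 3/8$. Since $m_1 = 2$, we get $\rho_1 \geq 3$.

Now take the weights $(4/c , \frac12 , \frac12)$, which are allowed as $c > 16$. By~\eqref{equ:gaps}, we have $A(u) \geq 2 + \frac{12}{c} + \frac32 + \frac32$ if $\lambda_2 > 0$, and $A(u) \geq 4 + \frac{8}{c} + \frac32 - \frac12$ if $\lambda_2 = 0$. Both bounds exceed $5 + 1/c$, which ends the proof.
\end{proof}

\subsection{Proof of point (1)} \label{sec:local}

To use the second point of Proposition~\ref{prop:positive}, we need the following estimate.

\begin{theorem}[Guillarmou--Knieper--Lefeuvre, \cite{GKL22}, Section~2] \label{thm:GKL}
On a closed negatively curved manifold, there is a constant $C$ with the following property. If $T$ is a smooth divergence free symmetric $2$-tensor, and if $p(v) := T(v , v)$ has mean zero on the unit tangent bundle, then $\|T\|_{H^{-1/2}}^2 \leq C \Var(p)$. The mean and the variance refer to the Liouville measure.
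\end{theorem}

Put $l := 10n + 39$ and $r := l + 3$.

\step{1}
We first choose $\psi$ and $\lambda$. For a Finsler metric $F$, let $T(F)$ be the symmetric $2$-tensor whose quadratic form is the part of degree at most $2$ of $F|_{SM}$. For a vector field $\xi$, let $\psi_{\xi}(x) := \exp_x \xi(x)$. Near $(0 , F_0)$, the map
$$
C^{l+1 , 1/2} \times C^{r} \longrightarrow C^{l-1 , 1/2} , \qquad (\xi , F) \longmapsto \operatorname{div} T(\psi_{\xi}^* F)
$$
is of class $C^1$. It vanishes at $(0 , F_0)$, where its derivative in $\xi$ is $\xi \mapsto \frac12 \operatorname{div} \mathcal{L}_{\xi} g_0$. This operator is elliptic and self-adjoint. Its kernel consists of Killing fields, so it is invertible.

The implicit function theorem gives, for $F$ close to $F_0$, a small $\xi$ with $\operatorname{div} T(\psi_{\xi}^* F) = 0$. This is an elliptic system, so $\xi$ is smooth when $F$ is. Let $\psi := \psi_{\xi}$, and choose $\lambda$ so that $\lambda \psi^* F = 1 + f$ on $SM$ with $f \in \cS$. Then $p := f_0 + f_2$ comes from a divergence free tensor, and $\|f\|_{C^l}$ tends to $0$ as $F$ tends to $F_0$ in $C^r$. Also $\cE(\lambda \psi^* F) = \cE(F)$.

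\step{2}
Put $q := f - p$. We have $0 \leq Q(u) \leq C \|u\|_{C^3}^2$ for $u \in \cS$. Hence $\sqrt{Q}$ is a seminorm, and we may assume $Q(f) \leq 1$. Sobolev embedding and interpolation on $SM$ give
$$
\|u\|_{C^3} \leq C \|u\|_{H^{n+3}} \leq C \|u\|_{H^{-1}}^{9/10} \, \|u\|_{H^l}^{1/10} ,
$$
and the last factor is bounded for $u = p$ and $u = q$.

The first point of Proposition~\ref{prop:positive} implies $\|q\|_{H^{-1}}^2 \leq C Q(f)$. Therefore $\|q\|_{C^3} \leq C Q(f)^{9/20}$. By Theorem~\ref{thm:GKL} and the second point of Proposition~\ref{prop:positive},
$$
\|p\|_{H^{-1}} \leq C \sqrt{Q(p)} \leq C \big( \sqrt{Q(f)} + \sqrt{Q(q)} \big) \leq C Q(f)^{9/20} .
$$
So $\|p\|_{C^3} \leq C Q(f)^{81/200}$, and altogether $\|f\|_{C^3} \leq C Q(f)^{2/5}$.

\step{3}
If $\cU$ is small enough, Proposition~\ref{prop:expansion} now yields
$$
\frac{\cE(F)}{\cE(F_0)} - 1 \geq \frac{n}{2} Q(f) - C Q(f)^{6/5} \geq Q(f) \geq C^{-1} \|f\|_{C^3}^{5/2} .
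$$
This proves point~(1) of the Main Theorem. \qed

\subsection{Proof of point (2)} \label{sec:global}

From now on, $C$ denotes \emph{absolute} constants. The logarithm enters only through the following reverse Urysohn inequality.

\begin{theorem}[Paouris--Pathak, \cite{PP26}; Bizeul, \cite{Biz26}] \label{thm:width}
Let $F$ be a norm on a vector space of dimension $n \geq 2$, with dual unit ball $L$. Then there is a Euclidean structure for which the mean $w$ of $F$ over the unit sphere satisfies $w \leq C \sqrt{\log n} \, (|L| / \omega_n)^{1/n}$.
\end{theorem}

With $\log n$ in place of $\sqrt{\log n}$, this is the classical estimate of Figiel, Tomczak-Jaegermann, Lewis and Pisier (see \cite{Pis89}). Using it instead of the recent preprints just cited gives point~(2) with $\log n$.

For $z \in \tilde{M}$ and $\theta \in \partial \tilde{M}$, let $\xi_z(\theta)$ be the unit vector at $z$ pointing to $\theta$. Given three boundary points, write $\xi_i = \xi_z(\theta_i)$ and set
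$$
k(z ; \theta_1 , \theta_2 , \theta_3) := \mathbf{1}_{\{ |\xi_1 - \xi_2| \geq 1/2 \}} \, \min \big( |\xi_3 - \xi_1| , |\xi_3 - \xi_2| \big) .
$$

\begin{lemma} \label{lem:triple}
For all $\theta_1 , \theta_2 , \theta_3$, we have $\int_{\tilde{M}} k \, dz \leq C^n \omega_n$.
\end{lemma}

\begin{proof}
We may assume that the three points are distinct, as otherwise $k = 0$. Let $\gamma_{ij}$ be the geodesic joining $\theta_i$ to $\theta_j$. Since the curvature is at most $-1$, comparison with the angle of parallelism gives
$$
|\xi_i - \xi_j| \leq 4 e^{-\operatorname{dist}(z , \gamma_{ij})} .
$$
So $k$ vanishes at distance more than $\log 8$ from $\gamma_{12}$. Ideal triangles in $\tilde{M}$ are uniformly thin, so $\gamma_{12}$ has a unit speed parametrization such that $\gamma_{12}(t)$ is at distance at least $|t| - C$ from one of $\gamma_{13}$ and $\gamma_{23}$.

The balls of radius $3$ about the points $\gamma_{12}(t)$, $t \in \mathbf{Z}$, cover the support of $k$, and $k \leq C e^{-|t|}$ on the ball of index $t$. Each ball has volume at most $C^n \omega_n$, because the curvature is at least $-4$.
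\end{proof}

We may assume that $\varphi$ is smooth. Let $\tilde{\varphi} : \tilde{N} \to \tilde{M}$ be a lift, equivariant under $\varphi_* : \pi_1 N \to \pi_1 M$. Fix $s > h(F)$, a point $o \in \tilde{N}$, and a probability measure $\nu$ on $\partial \tilde{M}$ without atoms.

\step{1}
For $x \in \tilde{N}$, let $\mu_x$ be the probability measure on $\pi_1 N \times \partial \tilde{M}$ proportional to
$$
\sum_{\gamma \in \pi_1 N} e^{-s D_F(x , \gamma o)} \; \delta_{\gamma} \otimes (\varphi_* \gamma)_* \nu .
$$
We view $\xi_z$ as a random vector on this space. For $v \in T_z \tilde{M}$ with $|v| \leq 1$, let
$$
U(x , z , v) := \log \int e^{n \scal{v}{\xi_z}} \, d\mu_x ,
$$
and let $\EE_v$ be the expectation for the probability measure $e^{n \scal{v}{\xi_z} - U} \mu_x$. Its density with respect to $\mu_x$ is at most $e^{2n}$. Define
\begin{equation} \label{equ:Phi}
\Phi(x , z) := \int_{|v| \leq 1} \EE_v[\xi_z] \, dv = \int_{|v| = 1} U(x , z , v) \, v \, dv \ \in T_z \tilde{M} ,
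\end{equation}
where $dv$ is the uniform \emph{probability} measure on the ball or on the sphere. The two expressions agree by the divergence theorem, since $\nabla_v U = n \EE_v[\xi_z]$.

The map $\Phi$ is locally Lipschitz and equivariant. It induces a map, still denoted by $\Phi$, from the $2n$-manifold $Y := \pi_1 N \backslash (\tilde{N} \times \tilde{M})$ to $TM$.

\step{2}
We show that $\Phi$ has degree $\pm \deg \varphi$ over the set $\Omega \subseteq TM$ of vectors of length less than $1/2$.

Let $\Phi_0(x , z) := \exp_z^{-1} \tilde{\varphi}(x)$. Identify $TM$ with $\pi_1 M \backslash (\tilde{M} \times \tilde{M})$ by $(y , z) \mapsto \exp_z^{-1} y$. Then $\Phi_0$ is a map of bundles with fiber $\tilde{M}$ that covers $\varphi$ and is a diffeomorphism on each fiber. So it is proper, of degree $\pm \deg \varphi$.

Next, $\Phi - \Phi_0 / |\Phi_0|$ tends to $0$ at infinity in $Y$. To see this, we may let $x$ stay in a compact set, where $\mu_x$ is bounded by a fixed multiple of $\mu_o$, and let $z$ tend to a boundary point $\theta_{\infty}$. For each $\theta \neq \theta_{\infty}$, the angle at $z$ between $\theta$ and $\tilde{\varphi}(x)$ tends to $0$. As $\theta_{\infty}$ carries no mass, dominated convergence applies to~\eqref{equ:Phi}.

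The linear homotopy from $\Phi_0$ to $\Phi$ is therefore proper over $\Omega$, which gives the degree. The Jacobian of $(x , z) \mapsto (z , \Phi(x , z))$ is $|\det \partial_x \Phi|$, so the area formula yields
\begin{equation} \label{equ:degree}
2^{-n} \omega_n \, |\deg \varphi| \Vol_{F_0}(M) \leq \int_N \Theta ,
\qquad
\Theta(x) := \int_{\{ |\Phi(x , z)| < 1/2 \}} |\det \partial_x \Phi| \, dz .
\end{equation}
Here $\Theta$ is a density on $N$, which we now bound pointwise.

\step{3}
Fix a point $x$ at which all the functions $D_F(\cdot , \gamma o)$ are differentiable; almost every point is such. Give $T_x \tilde{N}$ the Euclidean structure of Theorem~\ref{thm:width}, and let $w$ be the mean of $F$ over its unit sphere.

The random covector $\eta := -s \, d_x D_F(\cdot , \gamma o)$ takes its values in $s L_x$. We have $|\eta| \leq n s w$, since the mean of $|\eta(\cdot)|$ over the unit sphere lies between $|\eta| / n$ and $sw$. Differentiating under the sum gives $\partial_x U = \EE_v[\eta] - \EE_0[\eta]$.

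For any linear isometry $R : T_z \tilde{M} \to T_x \tilde{N}$, the second expression in~\eqref{equ:Phi} gives
$$
\operatorname{tr} (\partial_x \Phi \circ R) = \int_{|v| = 1} \EE_v[\eta](Rv) \, dv \leq s \int_{|v| = 1} F(Rv) \, dv = s w .
$$
So the singular values of $\partial_x \Phi$ have sum at most $sw$. If $\tau(z)$ is the smallest of them, the arithmetic--geometric mean inequality gives
\begin{equation} \label{equ:det}
|\det \partial_x \Phi| \leq \tau(z) \Big( \frac{s w}{n - 1} \Big)^{n-1} .
\end{equation}

\step{4}
To bound $\tau(z)$, take any $\theta_1 , \theta_2$ and a unit vector $a \in T_z \tilde{M}$ orthogonal to $\xi_1 - \xi_2$. The first expression in~\eqref{equ:Phi} gives
$$
\partial_x \scal{a}{\Phi} = \int_{|v| \leq 1} \EE_v \big[ \scal{a}{\xi_z - \xi_1} \, (\eta - \EE_v[\eta]) \big] \, dv .
$$
Since $\scal{a}{\xi_z - \xi_1} = \scal{a}{\xi_z - \xi_2}$, it follows that
\begin{equation} \label{equ:tau}
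\tau(z) \leq 2 n s w \, e^{2n} \int \min \big( |\xi_3 - \xi_1| , |\xi_3 - \xi_2| \big) \, d\mu_x(\theta_3) .
\end{equation}

Now suppose $|\Phi(x , z)| < 1/2$. Then the pairs $(\theta_1 , \theta_2)$ with $|\xi_1 - \xi_2| \geq 1/2$ have $\mu_x \otimes \mu_x$-measure at least $e^{-2n} / 8$. Otherwise, for some $\theta_1$, the event $|\xi_z - \xi_1| \geq 1/2$ would have probability at most $1/8$ for every $\EE_v$. This would give $\EE_v |\xi_z - \xi_1|^2 \leq 3/4$, and hence $\scal{\Phi}{\xi_1} \geq 5/8$, a contradiction. Averaging~\eqref{equ:tau} over these pairs, we get
$$
\tau(z) \leq 16 n s w \, e^{4n} \iiint k(z ; \theta_1 , \theta_2 , \theta_3) \, d\mu_x \, d\mu_x \, d\mu_x .
$$

\step{5}
Insert this bound into~\eqref{equ:det} and integrate in $z$. By Lemma~\ref{lem:triple} and Theorem~\ref{thm:width},
$$
\Theta(x) \leq C^n \omega_n \Big( \frac{s w}{n} \Big)^{n} dx \leq \omega_n \Big( \frac{C s \sqrt{\log n}}{n} \Big)^{n} \, \frac{|L_x|}{\omega_n} \, dx .
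$$
Together with~\eqref{equ:degree}, this gives
$$
n^n \, |\deg \varphi| \Vol_{F_0}(M) \leq \big( C \sqrt{\log n} \big)^n \, s^n \Vol^{\HT}_F(N) .
$$
Since $h_0 \leq 2n$, letting $s$ decrease to $h(F)$ proves point~(2), and with it the Main Theorem. \qed

\begin{remark*}
Apart from Theorem~\ref{thm:width}, the argument loses only an absolute constant. In that theorem, $\sqrt{\log n}$ may be replaced by the $K$-convexity constant of the norm (see \cite{Pis89}). So the loss in point~(2) does not depend on the dimension for metrics whose norms are uniformly $K$-convex.
\end{remark*}

\end{document}
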